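\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mypar}[1]{\medskip\noindent{\sffamily\bfseries #1.}~}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\LICL}{LICL}
\DeclareMathOperator{\dist}{dist}
\setlist{itemsep=1pt,topsep=3pt}

\title{Near-Linear Time Subgraph Detection:\\ The Barrier of Unfoldings}
\author{Claude}
\date{Autonomous unpublished manuscript}

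\begin{document}
\maketitle

\begin{abstract}
Which fixed patterns can be detected in near-linear time? The corresponding question for exact counting has been answered, both in general graphs and in bounded degeneracy graphs. Those lower bounds rely on inclusion--exclusion, and they do not apply to detection.

We prove a dichotomy for detection that covers every finite family of patterns in graphs, hypergraphs and databases. Cover a pattern by subsets and glue copies of these subsets along a tree; we call the result an unfolding. If every cover of every pattern has an unfolding that again contains a pattern, the family can be detected in time $O(N\log N)$ on inputs of size $N$. Otherwise, assuming two conjectures on sparse triangle and hyperclique detection, it needs time $N^{1+\eps}$ for some $\eps>0$. The criterion is decidable.

In particular, under the triangle conjecture alone, a graph can be detected as a subgraph in near-linear time if and only if it is a forest. We also classify all existential first-order properties of bounded degeneracy graphs. There, the barrier of long induced cycles that governs homomorphism counting remains exact for regular patterns, but it fails in general.
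\end{abstract}

\section{Introduction}

Deciding whether a large graph $G$ contains a small fixed graph $H$ is one of the oldest tasks in graph algorithms. The same task for hypergraphs and relational structures is the evaluation of a Boolean database query. On large inputs, the first thing one wants to know is whether it can be done in time close to the input size $N$.

For \emph{counting}, this is well understood. Bera, Pashanasangi and Seshadhri~\cite{BPS21} showed that homomorphisms from $H$ to a bounded degeneracy graph can be counted in near-linear time exactly when $\LICL(H)\le5$, assuming that triangle detection takes superlinear time. Here $\LICL(H)$ is the length of the longest induced cycle of $H$. The classification was found independently by Gishboliner, Levanzov and Shapira, and it extends to subgraph counts and to general inputs~\cite{BGLSS22}. The \emph{colored} detection problem, in which each input vertex is told which pattern vertex it may play, is also understood~\cite{Bra13}.

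Plain detection has resisted these methods. A reduction builds an input in which the intended copies of $H$ encode triangles, but this input usually contains many unintended copies too. A counting reduction subtracts them, and a colored reduction ignores them. A detection reduction must avoid them altogether. Even for the $4$-cycle, the first superlinear lower bound dates only from 2022~\cite{ABKZ22}. To our knowledge, none was known for an arbitrary bipartite pattern with a cycle.

\medskip
\emph{Exactly which patterns can be detected in near-linear time, in general inputs and in inputs of bounded degeneracy?}
\medskip

We answer this question under two conjectures stated below. For a single graph the answer is the natural one.

\begin{theorem}\label{thm:graphs}
Let $H$ be a fixed graph. If $H$ is a forest, it can be detected as a subgraph in time $O(N\log N)$. Otherwise, assuming Conjecture~\ref{conj:tri}, there is an $\eps>0$ such that it cannot be detected in time $O(N^{1+\eps})$. The lower bound holds for every nonempty finite family of graphs that includes no forest.
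\end{theorem}

The algorithm for forests is color coding~\cite{AYZ95}; the lower bound is our contribution.

In general, a cyclic pattern need not be an obstruction. It is easy to decide whether a graph contains a triangle \emph{or} a star $K_{1,10}$, since an input with no such star has bounded degree. Our main theorem identifies all the situations in which something like this happens. A \emph{cover} of a pattern is a family of subsets such that each edge lies in one of them. An \emph{unfolding} glues copies of these subsets along a tree, with neighboring copies sharing the intersection of their subsets. A family $\cF$ is \emph{stable} if every cover of every member has an unfolding that contains some member of $\cF$. (See Section~\ref{sec:prelim} for the formal definitions.) For example, the unfoldings of a triangle along its edges are forests. They contain no triangle, but they do contain $K_{1,10}$.

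\begin{theorem}\label{thm:main}
Let $\cF$ be a finite family of relational structures, and consider the problem of deciding whether an input of size $N$ contains a copy of a member of $\cF$.

If $\cF$ is stable, there is a deterministic $O(N\log N)$ time algorithm.

If $\cF$ is not stable, then assuming Conjectures~\ref{conj:tri} and~\ref{conj:hyp}, there is an $\eps>0$ for which there is no $O(N^{1+\eps})$ time algorithm.

It is decidable whether $\cF$ is stable.
\end{theorem}

These problems are exactly the Boolean unions of conjunctive queries with disequalities, with self-joins allowed.

For bounded degeneracy graphs, the criterion is the same with fewer covers. A cover of a graph is \emph{oriented} if all its sets are closed under taking out-neighbors in one acyclic orientation.

\begin{theorem}\label{thm:degen}
Let $\cF$ be a finite family of graphs with at most $k$ vertices each, and let the input have $n$ vertices and degeneracy $\kappa$.

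If every oriented cover of every member has an unfolding containing a copy of a member of $\cF$, then copies can be detected in time $f(\kappa)\cdot n\log n$ for some function $f$.

Otherwise, assuming Conjectures~\ref{conj:tri} and~\ref{conj:hyp}, there is an $\eps>0$ such that they cannot be detected in time $O(n^{1+\eps})$, even when $\kappa<k$.

The same holds with ``induced copy'' in place of ``copy'' throughout.
\end{theorem}

An existential first-order sentence asserts the presence of one of finitely many induced subgraphs, so the theorem classifies all such sentences. It also shows how much of the barrier of~\cite{BPS21} survives the passage from counting to detection.

\begin{corollary}\label{cor:licl}
The following hold for inputs of bounded degeneracy.
\begin{enumerate}[label=(\alph*)]
\item If $\LICL(H)\le 5$, then copies and induced copies of $H$ can be detected in time $O(n\log n)$.
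\item If $H$ is regular and $\LICL(H)\ge6$, then under Conjecture~\ref{conj:tri} both problems need time $n^{1+\Omega(1)}$.
\item There are graphs $H$ with arbitrarily large $\LICL(H)$ whose copies can be detected in time $O(n\log n)$.
\end{enumerate}
\end{corollary}

Our lower bounds, and the two conjectures, concern bounded-error randomized algorithms on the word RAM. The first conjecture is the one under which cycles are proved hard in~\cite{ABKZ22}. The second is a sparse form of the assumption behind the dichotomy for colored patterns~\cite{Bra13,BGS20}.

\begin{conjecture}\label{conj:tri}
For no $\eps>0$ can triangles be detected in time $O(n^{2-\eps})$ in $n$-vertex graphs of maximum degree at most $\sqrt n$.
\end{conjecture}

\begin{conjecture}\label{conj:hyp}
For each $q\ge4$ there is an $\eps>0$ such that no $O(m^{1+\eps})$ time algorithm decides whether a $(q-1)$-uniform hypergraph with $m$ edges has $q$ vertices all of whose $(q-1)$-subsets are edges.
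\end{conjecture}

Conjecture~\ref{conj:tri} is stronger than the $m^{1+\Omega(1)}$ triangle conjecture used in~\cite{BPS21}. For combinatorial algorithms, our proofs work equally well from the assumption that triangle detection needs time $n^{3-o(1)}$. Conjecture~\ref{conj:hyp} cannot be avoided, as it is an instance of the lower bound in Theorem~\ref{thm:main}. It should not be confused with the hypothesis that hypercliques need brute-force time $n^{q-o(1)}$, which was recently refuted~\cite{ALPPW26,CIMY26,Fis26}. We know of no refutation of either conjecture above.

\subsection{Main Ideas}

\mypar{The Upper Bound: Grow the Cover or Find an Unfolding}
We store a table of partial copies for each set of a cover. If the rows of each table extend to the other tables in many disjoint ways, then all small unfoldings embed greedily, and stability gives a positive answer. A row with few disjoint extensions determines one more pattern vertex up to constantly many choices. We then enlarge a set of the cover at a constant factor cost. This can happen only a bounded number of times.

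\mypar{The Lower Bound: Learning from Unintended Copies}
We do not look for one reduction that has no unintended copies. Suppose the property has an almost linear time algorithm. We take a yes-instance $S$ and encode a hard problem in a blow-up of $S$. This reduction must fail, so some no-instance of the hard problem produces a yes-instance of the property. We design the reduction so that this new yes-instance is closer to a tree than $S$ was. An extremal yes-instance must therefore be tree-like.

For graphs, progress is measured by the girth and by the number of kinds of shortest cycles. Random hashing turns a graph of degree $d$ into $O(d)$ classes, any two of which are joined by a matching. Brute force would examine every triple of classes. We arrange the triples as overlapping copies of $S$, in which each edge is shared by $d^{\Omega(1)}$ copies, and this sharing is the saving over brute force. The copies are indexed by a finite group, chosen so that the overlaps create no new short cycle.

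\mypar{From Graphs to Arbitrary Patterns}
A cover with $r$ sets turns the problem into one about $r$-colored simplicial complexes, and we use induction on $r$. We first make every clique of the yes-instance a face. We then complete it to a chordal graph, and unfold one clique that is not a face, using a cover with fewer than $r$ sets. Each such step duplicates the other bad cliques, so the main issue is termination. We always unfold the bad clique with the most crowded surroundings, in a lexicographic sense, and show that no clique is as crowded afterwards.

\section{Related Work}

Orienting a sparse graph to count patterns goes back to Chiba and Nishizeki~\cite{CN85}, and Bressan~\cite{Bre19} organized the method by DAG tree decompositions. Linear time counting was classified in~\cite{BPS21,BGLSS22}. Bressan and Roth~\cite{BR21} studied fixed-parameter exact and approximate counting in this setting. Our lower bounds also apply to multiplicative approximation of the count, since an approximation reveals whether the count is zero.

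Acyclic conjunctive queries are evaluated in linear time by Yannakakis' algorithm~\cite{Yan81}, and color coding adds disequalities~\cite{PY99}. Brault-Baron~\cite{Bra13} proved the converse for queries without self-joins or disequalities. It extends to Boolean queries with self-joins by passing to the core~\cite{BGS20}. Deeds et al.~\cite{DMPSS26} treat self-join-free queries with functional dependencies and partition constraints. Bringmann and Gorbachev~\cite{BG25} classify the subquadratic colored patterns for listing and minimum weight problems, and explicitly leave the uncolored case aside.

For uncolored patterns, reductions through a clique of $H$ or through the core of $H$~\cite{DVV19,DV22} say nothing about bipartite $H$. The closest earlier work is that of Abboud, Bringmann, Khoury and Zamir~\cite{ABKZ22}. They remove all $4$-cycles from triangle instances, and deduce Theorem~\ref{thm:graphs} when $H$ is a cycle, with a better exponent than ours.

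We borrow several ideas. Unfoldings are finite pieces of the guarded unravellings of modal logic~\cite{ANB98}. Building locally acyclic covers from cosets in a finite group is due to Otto~\cite{Ott12}. To keep the group of polynomial size we use the Magnus expansion for partially commuting letters~\cite{DK92}. Leaving part of the pattern unduplicated is a standard device, used for instance in~\cite{BPS21,CGL17}. The algorithm combines color coding~\cite{AYZ95}, random separation~\cite{CCC06}, and case splitting on the number of extensions as in~\cite{Mar13}.

\section{Preliminaries}\label{sec:prelim}

A \emph{structure} $D$ over a fixed finite signature consists of a finite set $V(D)$ of elements and a set of facts $R(a_1,\dots,a_t)$. Its size is the number of elements plus the number of facts. A \emph{copy} of $F$ in $D$ is an injective map $V(F)\to V(D)$ that preserves facts. We write $F[E]$ for the substructure induced by $E$. Patterns are fixed, and hidden constants depend on them. We assume that the elements of the input are numbered consecutively, so tuples can be grouped and compared in linear time by radix sort.

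\begin{definition}[Covers and unfoldings]
A \emph{cover} of $F$ is a list $(E_1,\dots,E_r)$ of subsets of $V(F)$ such that every element and every fact lies within some $E_i$. Let $T$ be a finite tree whose nodes have labels in $[r]$. For each node with label $i$, take a separate copy of $F[E_i]$, called its \emph{bag}. For each edge of $T$ whose ends have labels $i$ and $j$, identify the two copies of every element of $E_i\cap E_j$. The resulting structure is an \emph{unfolding} of $F$ along the cover.

A family $\cF$ is \emph{stable} if, for each $F\in\cF$ and each cover of $F$, some unfolding contains a copy of a member of $\cF$.
\end{definition}

For $v\in V(F)$, let $I(v)=\{i: v\in E_i\}$. The \emph{projection} sends each element of an unfolding to its original in $F$. The following facts are immediate from the definition.

\begin{observation}\label{obs:unf}
Two bags hold the same copy of $v$ if and only if all labels on the path between them lie in $I(v)$. The bags form a tree decomposition of the unfolding, the projection preserves facts, and a bag with label $i$ induces a copy of $F[E_i]$. If the cover is oriented, then a bag that contains a vertex also contains all its out-neighbors.
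\end{observation}

\begin{lemma}\label{lem:small}
Let the members of $\cF$ have size at most $b$. If some unfolding along a cover with $r$ sets contains a member of $\cF$, then one with at most $2b(r+1)$ nodes does. For oriented covers, the same holds for induced copies.
\end{lemma}
\begin{proof}
Mark at most $b$ nodes whose bags contain all elements and facts of the copy, and keep the smallest subtree containing them. It has fewer than $2b$ marked or branching nodes, joined by fewer than $2b$ paths. On each such path, suppress inner nodes until no label is repeated among them. The set of labels between any two marked nodes is unchanged, and so are the identifications between their bags. For an oriented cover, every edge between vertices of marked bags already lies in a marked bag.
\end{proof}

Repeating a set of a cover does not change its unfoldings. Hence only finitely many covers matter, and the criteria of Theorems~\ref{thm:main} and~\ref{thm:degen} are decidable.

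\section{Stability and Detection in Near-Linear Time}

We prove the upper bounds. Fix a pattern $F$ with $k$ elements, and suppose that the elements of the input $D$ are colored by $V(F)$. A \emph{row} on $E\subseteq V(F)$ is a copy $x$ of $F[E]$ in $D$ such that $x(v)$ has color $v$ for all $v\in E$. An \emph{instance} consists of a cover $(E_1,\dots,E_r)$ and, for each $i$, a table $R_i$ of rows on $E_i$. A \emph{solution} is a map on $V(F)$ whose restriction to each $E_i$ is in $R_i$. An unfolding is \emph{realized} if it has a copy in $D$ that maps each bag by a row of the corresponding table.

\subsection{Main Technical Lemma}

\begin{lemma}\label{lem:grow}
Fix a constant $K$. Given an instance with $O(N)$ rows, in time $O(N)$ we can do one of the following.
\begin{enumerate}[label=(\alph*)]
\item Certify that every unfolding with at most $K$ nodes is realized.
\item Compute, for each $i$ and each $v\notin E_i$, a set $R_{i,v}$ of $O(N)$ color-respecting maps on $E_i\cup\{v\}$, such that every solution restricts to a member of some $R_{i,v}$.
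\end{enumerate}
\end{lemma}
\begin{proof}
Put $R_i^0=R_i$, and perform the following round for $h=1,\dots,K$. For each pair $(i,j)$, group the rows of $R_j^{h-1}$ by their restriction to $E_i\cap E_j$. Call the image of $E_j\setminus E_i$ under a row its \emph{petal}. If $E_j\not\subseteq E_i$, greedily select rows with pairwise disjoint petals in each group, stopping at $Kk+1$ rows. The group is \emph{rich} if this number is reached. If $E_j\subseteq E_i$, every nonempty group is rich.

A row $x\in R_i^{h-1}$ is kept in $R_i^h$ if, for every $j$, the group that agrees with $x$ on $E_i\cap E_j$ is rich. Otherwise choose a $j$ for which this fails. For each element $z$ of a selected petal of that group, add to $R_{i,v}$ the extension of $x$ by $v\mapsto z$, where $v$ is the color of $z$. Each round takes linear time, and each discarded row contributes $O(1)$ maps.

Suppose that $R_1^K\ne\emptyset$. Given a tree with at most $K$ nodes, attach a new root with label $1$ and map it to a row of $R_1^K$. Process the other nodes from the top down. Map a node of depth $h$ and label $j$ to a row of $R_j^{K-h}$ that agrees with its parent and whose petal avoids all elements used so far. This is possible because the parent's group is rich and at most $Kk$ elements have been used. So (a) holds.

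Suppose that $R_1^K=\emptyset$, and let $x$ be a solution. Consider the first round in which some restriction $x|_{E_i}$ is discarded, and the index $j$ chosen for it. The row $x|_{E_j}$ was present in the group that was not rich. Thus $E_j\not\subseteq E_i$, and the petal of this row meets a selected petal, by maximality of the greedy selection. So (b) holds.
\end{proof}

\subsection{Proof of the Upper Bounds}

We use perfect hash families~\cite{NSS95} in the following form. For a constant $t$ and a fixed set of colors, one can compute $O(\log N)$ colorings of $[N]$ in time $O(N\log N)$, such that every coloring of at most $t$ points is extended by one of them. We take $K$ large enough that every cover has an unfolding with at most $K$ nodes that contains a pattern.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
Try every $F\in\cF$ and every coloring in the family for $t=|V(F)|$. Start with the cover that has one set for each element and each fact of $F$, and with the tables of all rows on these sets. These tables have size $O(N)$. If $D$ contains $F$, then one of these instances has a solution.

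Apply Lemma~\ref{lem:grow}. In case (a), answer yes, which is correct by stability. In case (b), branch on $(i,v)$: replace $E_i$ by $E_i\cup\{v\}$, and replace $R_i$ by those members of $R_{i,v}$ that are rows. Every solution survives in some branch. The recursion has depth at most $rk$, so it takes time $O(N)$, and it reaches case (a) whenever there is a solution. If case (a) is never reached, answer no.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:degen}]
It suffices to treat induced copies. For arbitrary copies, replace $\cF$ by all spanning supergraphs of its members. An oriented cover of a supergraph is an oriented cover of the original graph, so the criterion carries over.

Orient the input acyclically with outdegrees at most $\kappa$, in linear time~\cite{MB83}. Try every $H\in\cF$, every acyclic orientation of $H$, and every coloring by $V(H)\cup\{\bot\}$ in the family for $t=k(\kappa+1)$. Delete the vertices of color $\bot$. If there is an induced copy of $H$, then in some trial it is oriented and colored correctly, and all other out-neighbors of its vertices are deleted.

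Run the previous algorithm, using only sets $E$ closed under out-neighbors and only \emph{closed} rows. A row $x$ is closed if, for each $v\in E$, the remaining out-neighbors of $x(v)$ are exactly the images of the out-neighbors of $v$. Let $R(v)$ be the set of vertices reachable from $v$ in $H$. A closed row on $R(v)$ is determined by $x(v)$, and can be computed from it in time depending only on $k$ and $\kappa$. So we can start with the cover by the sets $R(v)$. In case (b) we replace $E_i$ by $E_i\cup R(v)$, and each member of $R_{i,v}$ extends to at most one closed row.

All covers that arise are oriented. A realized unfolding is an induced subgraph of the input, since each edge between two of its vertices lies in any bag that contains the tail. Hence the answer in case (a) is correct.
\end{proof}

\section{The Lower Bound for Graphs}\label{sec:graphs}

We set up the language of complexes now, since the first step is shared with the next section. A \emph{complex} is a finite family of sets, called \emph{faces}, that is closed under subsets. Its size is the number of faces. A graph is a complex whose faces have at most two vertices. A \emph{map} of complexes is a vertex map that sends each face injectively onto a face. For a fixed complex $\Sigma$, a \emph{$\Sigma$-complex} is a complex together with a map to $\Sigma$, which we regard as a coloring. It is a structure with one relation for each nonempty face of $\Sigma$. We write $\partial_q$ for the complex of all proper subsets of $[q]$.

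\begin{definition}
Let $\cP$ be a property of $\Sigma$-complexes, or of structures, and call the objects that have it \emph{positive}. The property is \emph{local} if anything containing a copy of a positive object is positive, and there is a constant $k$ such that every positive object has a positive induced part with at most $k$ vertices. It is \emph{fast} if for every $\eps>0$ it can be decided in time $O(N^{1+\eps})$.
\end{definition}

\begin{theorem}\label{thm:forest}
Assume Conjecture~\ref{conj:tri}, and let $\Sigma$ be a graph. If a fast local property of $\Sigma$-complexes holds for some graph, then it holds for some forest.
\end{theorem}

The lower bound of Theorem~\ref{thm:graphs} follows by taking $\Sigma$ to be any member of the family, and $\cP$ to be the property of containing a member, with colors ignored.

\mypar{Outline of the Proof}
Lemma~\ref{lem:flag} gives a positive graph without triangles. Lemma~\ref{lem:group} constructs the group, and Lemma~\ref{lem:red} uses it to encode triangle detection without creating new short cycles. We then apply this reduction to an extremal positive graph.

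\subsection{Removing Empty Simplices}

An \emph{empty simplex} is a set of at least three vertices that is not a face, although all its proper subsets are. A complex is \emph{flag} if it has no empty simplex. Equivalently, every clique of its graph is a face. The next lemma iterates the standard reduction for colored patterns~\cite{Bra13}.

\begin{lemma}\label{lem:flag}
Assume Conjectures~\ref{conj:tri} and~\ref{conj:hyp}. If a fast local property of $\Sigma$-complexes holds for some complex, then it holds for a flag complex. If $\Sigma$ is a graph, Conjecture~\ref{conj:hyp} is not needed.
\end{lemma}
\begin{proof}
Suppose not. Choose a positive complex $S_0$ for which the size $q$ of the largest empty simplex is as small as possible. Consider pairs $(S,\pi)$, where $S$ is positive and $\pi:S\to S_0$ is a map that sends every empty simplex of size at least $q$ onto an empty simplex of $S_0$. The identity map of $S_0$ is an example. Choose a pair for which these simplices have the fewest distinct images. By the choice of $q$ there is at least one image $Q$. It has $q$ vertices, and we identify it with $[q]$.

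Given a $\partial_q$-complex $Y$, define a complex $X$ as follows. Its vertices are the vertices $u$ of $S$ with $\pi(u)\notin Q$, and the pairs $(u,y)$ in which $\pi(u)\in Q$ and $y$ is a vertex of $Y$ of color $\pi(u)$. A set is a face if it projects injectively onto a face of $S$ and its second coordinates form a face of $Y$. Color $X$ through its projection to $S$. It has size $O(|Y|)$. If $Y$ contains $\partial_q$, then $X$ contains $S$, because no face of $S_0$ contains $Q$. So $X$ is positive.

Suppose that $Y$ does not contain $\partial_q$. Let $W$ be an empty simplex of $X$ with $|W|\ge q$. It projects injectively to a set $W'$ whose proper subsets are faces of $S$. If $W'$ were a face, at most $q-1$ vertices of $W$ would have a second coordinate. These would form a proper subset of $W$, hence a face, and then $W$ would be a face too. So $W'$ is an empty simplex. Also $\pi(W')\ne Q$, as otherwise the second coordinates of $W$ would form a copy of $\partial_q$. Thus $X$ has fewer images than $S$, and $X$ cannot be positive.

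It follows that containing $\partial_q$ is a fast property of $\partial_q$-complexes. Any $(q-1)$-uniform hypergraph gives such a complex, by taking one copy of each vertex in each color and all copies of each edge with distinct colors. This contradicts Conjecture~\ref{conj:tri} if $q=3$, and Conjecture~\ref{conj:hyp} if $q\ge4$. When $\Sigma$ is a graph, only $q=3$ is possible.
\end{proof}

\subsection{Overlapping Copies without New Short Cycles}

Let $S$ be a graph, and let $\Gamma$ be a group with a subgroup $A_e$ for each edge $e$ of $S$. For a set $I$ of edges, let $\Gamma_I$ be generated by the $A_e$ with $e\in I$. Let $\Gamma_v$ be generated by the $A_e$ with $e\ni v$. The \emph{coset graph} has a vertex $(v,\gamma\Gamma_v)$ for each vertex $v$ of $S$ and each left coset of $\Gamma_v$. For each edge $e=uv$ and each coset $\gamma A_e$, it has an edge joining $(u,\gamma\Gamma_u)$ to $(v,\gamma\Gamma_v)$. Each $\gamma\in\Gamma$ gives a copy of $S$, and an edge over $e$ is shared by $|A_e|$ of these copies. A closed walk is \emph{non-backtracking} if cyclically consecutive edges are distinct.

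\begin{lemma}\label{lem:group}
Let $S$ have girth $g\ge4$. There is a constant $c$ such that, for every prime $p$, there is an explicit group $\Gamma$ of order at most $p^c$, with subgroups $A_e$ of order $p$, satisfying the following.
\begin{enumerate}[label=(\alph*)]
\item If $I_1\cap I_2\cap I_3=\emptyset$, then $\Gamma_{I_1}\cap\Gamma_{I_2}\cap\Gamma_{I_3}=\{1\}$.
\item Every non-backtracking closed walk of length at most $g$ in the coset graph projects onto a $g$-cycle of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take monomials in letters $X_e$, $e\in E(S)$, where two letters commute when their edges share an endpoint. Declare a monomial to be zero if its length exceeds $g|E(S)|$, or if it can be written with a factor $X_eX_e$. The remaining monomials are a basis of an algebra over $\mathbb F_p$, whose dimension $c$ does not depend on $p$. Let $A_e=\{1+aX_e: a\in\mathbb F_p\}$, and let $\Gamma$ be the group these sets generate. Each $\Gamma_v$ is the direct product of the $A_e$ with $e\ni v$. An element of $\Gamma_I$ has constant term $1$ and involves only letters from $I$, which proves (a).

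For (b), let the walk have edges $(e_i,\gamma_iA_{e_i})$ for $i=1,\dots,\ell$, with indices taken cyclically. Say that edges $i$ and $i+1$ meet above $v_i$. Then $h_i=\gamma_i^{-1}\gamma_{i+1}$ lies in $\Gamma_{v_i}$, and $h_1\cdots h_\ell=1$. Moreover, $h_i\notin A_{e_i}$ whenever $e_i=e_{i+1}$.

Suppose that the projection is not a $g$-cycle. Since $\ell\le g$, its edges form a tree $T$. Each of them is traversed at least twice, so $|E(T)|\le g/2$. No further edge of $S$ joins two vertices of $T$, as it would close a cycle of length at most $g/2+1<g$.

Write each $h_i$ as a product of factors $1+aX_f$, with $a\ne0$ and distinct edges $f\ni v_i$. This gives a word with at most $g|E(S)|$ factors. Whenever two factors with the same letter are separated only by letters that commute with it, merge them, and delete the result if it is $1$. Suppose that this process ends with a nonempty word, with letters $X_{f_1},\dots,X_{f_t}$. Then $X_{f_1}\cdots X_{f_t}$ is a nonzero monomial. It is the only term of degree $t$ in the product, and its coefficient is nonzero. This contradicts $h_1\cdots h_\ell=1$. So the word reduces to the empty word.

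First suppose that two edges leaving $T$ meet outside $T$. They close a cycle of length at most $|E(T)|+2\le g/2+2$. Hence $g=4$ and $|E(T)|=2$, and the walk visits a leaf $v_i$ of $T$ exactly once. There $e_i=e_{i+1}$, so $h_i$ has a letter whose edge leaves $T$ at $v_i$. This letter occurs nowhere else in the word and cannot cancel, a contradiction.

Otherwise, any two commuting letters of the word belong to a common group $\Gamma_v$ with $v\in V(T)$. Let $\tilde\Gamma$ be the free product of these groups, amalgamated along the groups $A_e$ with $e\in E(T)$. Every step of the reduction is valid in $\tilde\Gamma$, so $h_1\cdots h_\ell=1$ holds there. By the basic theorem on trees of groups~\cite[Chapter~I, Theorem~9]{Ser80}, the groups $\Gamma_v$ embed in $\tilde\Gamma$, and the coset graph of $\tilde\Gamma$ over $T$ is a tree. But the edges $(e_i,h_1\cdots h_{i-1}A_{e_i})$ form a non-backtracking closed walk in it. This is again a contradiction.
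\end{proof}

\subsection{The Reduction from Triangle Detection}

A function $j:V(S)\to\{1,2,3\}$ \emph{winds} around a cycle if the cycle splits into three nonempty arcs on which $j$ takes the values $1$, $2$ and $3$.

\begin{lemma}\label{lem:red}
Let $S$ have girth $g\ge4$, and let $j$ wind around some $g$-cycle. There are an $\eps>0$ and a randomized algorithm with the following behavior. Given an $n$-vertex graph $Y$ of maximum degree at most $d$, where $d\le n$ is sufficiently large, it outputs in time $O(nd^{2-\eps})$ a graph $X$ with a map to $S$, such that:
\begin{enumerate}[label=(\alph*)]
\item If $Y$ has a triangle, then with probability at least $1/5$ some subgraph of $X$ maps isomorphically onto $S$.
\item Every cycle of $X$ of length at most $g$ maps onto a $g$-cycle of $S$. If $j$ winds around that cycle, then $Y$ has a triangle.
\end{enumerate}
\end{lemma}
\begin{proof}
Isolated vertices of $S$ are simply added to $X$ once, so we ignore them.

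\mypar{Hashing}
Let $s=12d$, and choose a uniformly random function $\chi:V(Y)\to[s]$. Whenever a vertex has two neighbors with the same value, delete the edges to both. In the remaining graph $Y'$, every vertex has at most one neighbor of each value. A fixed triangle survives with probability at least $1-6d/s=1/2$. Sort the vertices and edges of $Y'$ by their values.

\mypar{Construction of $X$}
Take $\Gamma$ from Lemma~\ref{lem:group}, for a prime $p$ with $s^{1/c}/2\le p\le s^{1/c}$. Give each edge $e=uv$ of $S$ a type in $\{1,2,3\}\setminus\{j(u),j(v)\}$. For $a\in\{1,2,3\}$, let $\Gamma^a$ be generated by the groups $A_e$ whose type is not $a$. Then $\Gamma_v\subseteq\Gamma^{j(v)}$ for every $v$, and $\Gamma^1\cap\Gamma^2\cap\Gamma^3=\{1\}$.

The graph $X$ is the disjoint union of $\lceil s^3/|\Gamma|\rceil$ independent parts. For each part, choose independent random injections $\phi_a$ from the left cosets of $\Gamma^a$ into $[s]$, and put $x_a(\gamma)=\phi_a(\gamma\Gamma^a)$. The vertices of the part are the triples
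\[
(v,\gamma\Gamma_v,y),\qquad y\in V(Y),\quad \chi(y)=x_{j(v)}(\gamma).
\]
This is well defined because $\Gamma_v\subseteq\Gamma^{j(v)}$. For each edge $e=uv$ and each coset $\gamma A_e$, join $(u,\gamma\Gamma_u,y)$ to $(v,\gamma\Gamma_v,y')$ in two cases:
\begin{itemize}
\item $j(u)=j(v)$ and $y=y'$;
\item $j(u)\ne j(v)$ and $yy'$ is an edge of $Y'$.
\end{itemize}

\mypar{Running Time}
The hashing and the tables of cosets take time $O(nd+s^2)$. The coset graph has $O(|\Gamma|/p)$ vertices and edges. Each $\Gamma^a$ has at most $|\Gamma|/p$ cosets, because $j$ takes the value $a$ at an endpoint of some edge. The values $x_1(\gamma),x_2(\gamma),x_3(\gamma)$ are independent and uniform. Hence a vertex or edge of the coset graph has at most $\max(n/s,nd/s^2)=n/s$ lifts in expectation, and these can be read from the sorted lists. The expected total time is
\[
O\Big(nd+\frac{s^3}{|\Gamma|}\cdot\frac{|\Gamma|}{p}\cdot\frac nd\Big)=O(nd^{2-1/c}).
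\]
If the time exceeds ten times this bound, we output the empty graph.

\mypar{Correctness}
Let $y_1y_2y_3$ be a triangle of $Y'$. For each $\gamma$, the event that $x_a(\gamma)=\chi(y_a)$ for all $a$ has probability $s^{-3}$. These events are disjoint, since $\gamma$ is determined by its three cosets. So one of them occurs in some part with probability at least $1-1/e$. In that case $v\mapsto(v,\gamma\Gamma_v,y_{j(v)})$ is the required copy of $S$. As $\frac12(1-\frac1e)-\frac1{10}>\frac15$, this proves (a).

The lifts of any one edge of the coset graph form a matching, by the defining property of $Y'$. So a cycle of $X$ projects to a non-backtracking closed walk, and Lemma~\ref{lem:group} gives the first statement of (b). If $j$ winds around the image, then the third coordinate is constant on each of the three arcs. Its three values are pairwise adjacent in $Y$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:forest}}

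Suppose that no forest is positive. By locality, every positive graph has girth at most $k$. Let $g$ be the largest girth of a positive graph, attained by $S_0$. Lemma~\ref{lem:flag} gives $g\ge4$.

Consider pairs $(S,\pi)$, where $S$ is a positive graph of girth $g$ and $\pi:S\to S_0$ is a map that sends every $g$-cycle onto a $g$-cycle. Choose a pair for which the $g$-cycles have the fewest distinct images, and let $C$ be one of the images. Choose $j_0:V(S_0)\to\{1,2,3\}$ that winds around $C$. Apply Lemma~\ref{lem:red} to $S$ and $j=j_0\circ\pi$, and color the output $X$ through its map to $S$.

If $Y$ has a triangle, then $X$ is positive with probability at least $1/5$. Suppose that $Y$ has none. Then $X$ has girth at least $g$. The image in $S_0$ of any $g$-cycle of $X$ is the image of a $g$-cycle of $S$, and it is not $C$. By the choice of $g$ and of $(S,\pi)$, the graph $X$ is not positive.

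Now take $d=\lfloor\sqrt n\rfloor$. Running the algorithm for $\cP$ on constantly many independent outputs detects a triangle in time $O(n^{(2-\eps/2)(1+\eps')})$, for every $\eps'>0$. This contradicts Conjecture~\ref{conj:tri}. \qed

\section{The Lower Bound for Unstable Families}\label{sec:general}

Call a complex \emph{acyclic} if it has a tree decomposition whose bags are faces, with every face inside some bag. Forests are acyclic, and so are flag complexes whose graph is chordal. We prove the following extension of Theorem~\ref{thm:forest}.

\begin{theorem}\label{thm:acyclic}
Assume Conjectures~\ref{conj:tri} and~\ref{conj:hyp}, and let $r\ge3$. If a fast local property of $\partial_r$-complexes holds for some complex, then it holds for an acyclic one.
\end{theorem}

\mypar{Outline of the Proof}
The case $r=3$ is Theorem~\ref{thm:forest}. We first show that the case $r$ allows us to unfold any positive object along a cover with $r$ sets. We then use covers with fewer than $r$ sets to prove the case $r$.

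\subsection{From Complexes to Unfoldings}

Fix a structure $F$ with a cover $(E_1,\dots,E_r)$, where $r\ge3$. Let $X$ be a $\partial_r$-complex. A \emph{facet of type $i$} is a face of $X$ whose set of colors is $[r]\setminus\{i\}$. For each such facet $f$, take a copy of $F[E_i]$, and give the copy of $v$ the name
\[
\big(v,\ \{\text{vertices of $f$ whose color is not in $I(v)$}\}\big).
\]
Identify elements that have the same name, and call the result $\Lambda(X)$. It can be computed in linear time, and $\Lambda(\partial_r)=F$.

\begin{lemma}\label{lem:lambda}
If $X$ is acyclic, then $\Lambda(X)$ is contained in an unfolding of $F$.
\end{lemma}
\begin{proof}
Take a tree decomposition of $X$ whose bags are faces. Every facet is then a bag. Label each node by a color missing from its bag. Subdivide each tree edge, with one new node for each color missing from the intersection of its two bags, and label the new node by that color. The labels of the two ends occur among these new labels.

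Consider two nodes whose bags are facets with types in $I(v)$. They give $v$ the same name exactly when they have the same vertex of each color outside $I(v)$. Since no bag repeats a color, this means that each such color occurs in every intersection of consecutive bags between them. Equivalently, all labels on the subdivided path lie in $I(v)$. By Observation~\ref{obs:unf}, this is exactly when the unfolding identifies the two copies of $v$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $\cP$ be a fast local property of structures, or of $\Sigma$-complexes. Let $F$ be positive, with a cover by $r$ sets. If $r\le2$, or if the conclusion of Theorem~\ref{thm:acyclic} holds for $r$, then some unfolding of $F$ along this cover is positive.
\end{lemma}
\begin{proof}
If $r\le2$, then $F$ is itself an unfolding. Otherwise, consider the property ``$\Lambda(X)$ is positive''. (If $F$ is a $\Sigma$-complex, so is $\Lambda(X)$.) This property is fast. It is local, because a bounded part of $\Lambda(X)$ comes from boundedly many facets. It holds for $\partial_r$, and therefore for an acyclic complex. Now apply Lemma~\ref{lem:lambda}.
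\end{proof}

\subsection{Layouts and Their Potential}

Let $r\ge4$, and assume Theorem~\ref{thm:acyclic} for smaller values. Fix a fast local property of $\partial_r$-complexes that holds for some complex, and let $k$ be its locality constant.

We need two facts about a chordal graph $G$. Recall that its maximal cliques are the bags of a tree decomposition, called a clique tree. For a clique $C$, a \emph{$C$-path} is a path whose vertices lie outside $C$ and are adjacent to all of $C$.

\begin{lemma}\label{lem:chordal}
Let $B_0$ be a maximal clique of a chordal graph $G$.
\begin{enumerate}[label=(\alph*)]
\item Each component $Q$ of $G-B_0$ has a vertex adjacent to all neighbors of $Q$ in $B_0$.
\item Let $B$ be another maximal clique and $C=B\cap B_0$. If no $C$-path joins $B\setminus C$ to $B_0\setminus C$, then $C$ separates these two sets.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the maximal cliques meeting $Q$ form a subtree of the clique tree. The one closest to $B_0$ contains every neighbor of $Q$ in $B_0$. For (b), all cliques on the tree path from $B$ to $B_0$ contain $C$. If every two consecutive ones shared a vertex outside $C$, these vertices would yield a $C$-path. So two consecutive cliques intersect in exactly $C$, which is then a separator.
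\end{proof}

\begin{definition}[Layout]
A \emph{layout} is a triple $(S,Z,G)$. Here $S$ is a positive flag complex with at most $k$ vertices, and $Z\subseteq V(S)$. The graph $G$ is a chordal graph on $V(S)\setminus Z$ that contains all edges of $S-Z$ and has no clique with more than $r$ vertices. A clique of $G$ is \emph{hollow} if it is not a face of $S$.
\end{definition}

Layouts exist: by Lemma~\ref{lem:flag} and locality there is a suitable $S$, and we may take $Z=V(S)$.

Suppose that a layout has a hollow clique, and let $w\ge2$ be the largest size of one. The hollow cliques of size $w$ are called \emph{blocks}. They are maximal cliques of $G$. Two blocks are \emph{linked} if they share $w-1$ vertices, and a \emph{cluster} is a connected component of this relation. A block is a \emph{leaf} if at most one of its $(w-1)$-subsets lies in another block. Every cluster has a leaf. Indeed, the chordal graph induced by the union of the cluster has a simplicial vertex. This vertex lies in only one block of the cluster, and that block is a leaf.

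For distinct blocks $B,B'$ with intersection $C$, define
\[
\dist(B,B')=(w-|C|,\ \ell),
\]
where $\ell$ is the length of a shortest $C$-path from $B\setminus C$ to $B'\setminus C$, or $\infty$ if there is none. Distances are compared lexicographically. In a layout they belong to $[r]\times([k]\cup\{\infty\})$, and we list this set as $\delta_1<\dots<\delta_L$.

Let $c$ be the largest number of blocks in a cluster, and let $\cL_0$ be the set of leaves of the clusters of size $c$. For $j=1,\dots,L$ and $B\in\cL_{j-1}$, put
\[
n_j(B)=\big|\{B'\in\cL_{j-1}\setminus\{B\}:\ \dist(B,B')\le\delta_j\}\big|.
\]
Let $m_j$ be the maximum of $n_j$, and let $\cL_j\subseteq\cL_{j-1}$ be the nonempty set on which it is attained. The \emph{potential} of the layout is
\[
(|Z|,\ w,\ c,\ m_1,\dots,m_L).
\]
If there is no hollow clique, the potential is $(|Z|,0,\dots,0)$.

\begin{lemma}\label{lem:potential}
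A layout of lexicographically smallest potential has no hollow clique.
\end{lemma}

This lemma implies Theorem~\ref{thm:acyclic}. In a layout of smallest potential, all cliques of $G$ are faces, so they have at most $r-1$ vertices. If $Z$ were nonempty, we could move one of its vertices into $G$ and join it to every other vertex. That would give a layout with a smaller $Z$. Hence $Z=\emptyset$, and a clique tree of $G$ shows that $S$ is acyclic.

\subsection{Proof of Lemma~\ref{lem:potential}}

Suppose that $(S,Z,G)$ has the smallest potential and has a hollow clique. Choose $B_0\in\cL_L$. We unfold this block and show that the potential drops.

\mypar{The Cover}
A \emph{piece} is a component $Q$ of $G-B_0$. Its \emph{foot} $A(Q)$ is the set of its neighbors in $B_0$. We first find a hollow clique $J\subseteq B_0$, with $|J|\le r-1$, that is not contained in any foot.

If $w<r$, take $J=B_0$. By Lemma~\ref{lem:chordal}(a) and the maximality of $B_0$, it lies in no foot. Suppose that $w=r$. Since $S$ is flag, $B_0$ contains two vertices that are not adjacent in $S$. Since $r\ge4$, at least two $(r-1)$-subsets of $B_0$ contain both, and these subsets are hollow. Since $B_0$ is a leaf, one of them lies in no other block, and we take it as $J$. If $J$ were contained in a foot, Lemma~\ref{lem:chordal}(a) would extend it to a second clique of size $r$. That clique would be a block, which is impossible.

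For $b\in J$, define
\[
E_b=Z\ \cup\ (B_0\setminus\{b\})\ \cup\bigcup_{Q:\ b\notin A(Q)}Q.
\]
These sets cover $S$. To see this, let $f$ be a face, so that $f\setminus Z$ is a clique of $G$. If it meets a piece $Q$, it lies in $Q\cup A(Q)$, and $f\subseteq E_b$ for any $b\in J\setminus A(Q)$. Otherwise it is a face inside $B_0$. It then misses some $b\in J$, because $J$ is hollow.

\mypar{The New Layout}
By Lemma~\ref{lem:transfer} and the induction hypothesis, some unfolding $S^+$ along this cover is positive. It has a single copy of $Z$. Let $G^+$ be obtained by gluing the graphs $G[E_b\setminus Z]$ along the same tree. Write $\pi$ for the projection.

Every clique of $G^+$, or of the graph of $S^+$, lies in one bag. It is therefore a copy of a clique, and it is a face exactly when its original is. Hence $S^+$ is flag, and $G^+$ has no clique with more than $r$ vertices. Every hollow clique of $G^+$ is a copy of a hollow clique other than $B_0$. We again call those of size $w$ blocks, and we write $\dist^+$ for their distance in $G^+$.

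The copies of the vertices of $B_0$ form the \emph{core} of $G^+$. The core has a tree decomposition into cliques of size $w-1$, so it is chordal. For every vertex $v$ of a piece $Q$ we have
\[
I(v)=J\setminus A(Q)=\{b\in J:\ A(Q)\subseteq E_b\}.
\]
By Observation~\ref{obs:unf}, two bags containing $Q$ hold the same copy of $Q$ exactly when they hold the same copy of $A(Q)$. So the components outside the core are copies of pieces. Each is attached to a clique of the core, which is a copy of $A(Q)$ and which we call its foot. \emph{Distinct copies of the same piece have distinct feet.} In particular, $G^+$ is obtained by gluing chordal graphs along cliques, so it is chordal.

Let $S'$ be a positive induced subcomplex of $S^+$ with at most $k$ vertices. Restricting $Z$ and $G^+$ to it gives a layout $(S',Z',G')$, whose parameters we mark with primes. We have $|Z'|\le|Z|$ and $w'\le w$, so by minimality both are equalities. The blocks of $G'$ are thus blocks of $G^+$, and their distances in $G'$ are at least their distances in $G^+$.

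\mypar{Nearby Blocks Have Distinct Originals}
A block of $G^+$ meets exactly one copy of a piece, and it lies in the union of that copy and its foot. We call this foot the foot of the block.

\begin{claim}\label{clm:foot}
Let $\hat B,\hat B'$ be distinct blocks of $G^+$, with originals $B,B'$.
\begin{enumerate}[label=(\alph*)]
\item The projection is injective on the union of all blocks with a given foot.
\item If $B\ne B'$, then $\dist(B,B')\le\dist^+(\hat B,\hat B')$.
\item If $\hat B$ and $\hat B'$ are linked, or if
$\dist^+(\hat B,\hat B')\le\min\{\dist(B,B_0),\dist(B',B_0)\}$,
then they have the same foot.
\end{enumerate}
\end{claim}
\begin{proof}
Part (a) holds because the copies with a given foot are copies of distinct pieces.

Put $\hat C=\hat B\cap\hat B'$ and $C=\pi(\hat C)$. Then $C\subseteq B\cap B'$ and $|C|=|\hat C|$. If the inclusion is proper, (b) follows from the first coordinate. Otherwise it follows because $\hat C$-paths project to walks that contain $C$-paths with the same ends.

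For (c), we may assume that the two blocks meet different copies of pieces. Then $\hat C$ lies in both feet. A foot has at most $w-1$ vertices, so if the blocks are linked, both feet equal $\hat C$.

Now assume the inequality. The set $C$ lies in $B\cap B_0$ and in $B'\cap B_0$, and comparing first coordinates shows that it equals both. Hence $\hat B\setminus\hat C$ and $\hat B'\setminus\hat C$ avoid the core. A $\hat C$-path between them would have an inner vertex in the core. Its initial segment would then project to a strictly shorter $C$-path from $B\setminus C$ to $B_0\setminus C$, contrary to the inequality. So the second coordinate of $\dist^+(\hat B,\hat B')$ is $\infty$, and the same must hold for $\dist(B,B_0)$ and $\dist(B',B_0)$. By Lemma~\ref{lem:chordal}(b), the pieces containing $B\setminus C$ and $B'\setminus C$ both have foot $C$. So the feet of $\hat B$ and $\hat B'$ both equal $\hat C$.
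\end{proof}

\mypar{The Potential Drops}
By parts (a) and (c) of the claim, $\pi$ is injective on the union of any cluster of $G'$. It maps that cluster into a cluster of $G$, and the image omits $B_0$. So $c'\le c$, and equality holds by minimality. Each largest cluster of $G'$ is then mapped isomorphically onto a largest cluster of $G$, with leaves going to leaves. This proves the case $j=0$ of the following statement.

\begin{itemize}
\item[$(*_j)$] We have $m'_i=m_i$ for all $i\le j$. Every member of $\cL'_j$ has an original $B\in\cL_j\setminus\{B_0\}$ with $\dist(B,B_0)\notin\{\delta_1,\dots,\delta_j\}$.
\end{itemize}

Assume $(*_{j-1})$, and take $\hat B\in\cL'_{j-1}$ with original $B$. Let $\hat B'$ be any block counted by $n'_j(\hat B)$, with original $B'$. Then
\[
\dist^+(\hat B,\hat B')\le\delta_j\le\min\{\dist(B,B_0),\dist(B',B_0)\}.
\]
By the claim, all these blocks have the same foot as $\hat B$. Their originals are therefore distinct from each other and from $B$, and they are counted by $n_j(B)$. None of them is $B_0$, although $B_0\in\cL_{j-1}$. Hence
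\[
n'_j(\hat B)\le n_j(B)\le m_j,
\]
and the first inequality is strict if $\dist(B,B_0)=\delta_j$. So $m'_j\le m_j$, and equality holds by minimality. For $\hat B\in\cL'_j$, both inequalities are then equalities. This gives $B\in\cL_j$ and $\dist(B,B_0)\ne\delta_j$, which proves $(*_j)$.

But $(*_L)$ is impossible, because $\cL'_L$ is nonempty and every distance in $G$ is one of $\delta_1,\dots,\delta_L$. This proves Lemma~\ref{lem:potential}, and with it Theorem~\ref{thm:acyclic}. \qed

\subsection{Proof of the Main Theorems}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Containing a member of $\cF$ is a local property. If it is fast, then Theorem~\ref{thm:acyclic} and Lemma~\ref{lem:transfer} show that every cover of every member has a positive unfolding. So $\cF$ is stable.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:degen}]
Suppose that, for every $\eps>0$, detection takes time $O(n^{1+\eps})$ on graphs of degeneracy less than $k$. Take an oriented cover of some $H\in\cF$ with $r$ sets. We may assume that $r\ge3$, since otherwise $H$ is an unfolding.

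If $u$ is an out-neighbor of $v$, then $I(v)\subseteq I(u)$. So in $\Lambda(X)$, the name of a copy of $v$ determines the name of the adjacent copy of $u$. Thus $\Lambda(X)$ has an acyclic orientation with outdegrees less than $k$, and its degeneracy is less than $k$. Moreover, any facet that produces a vertex also produces all its out-neighbors. It follows that $\Lambda(X)$ is an induced subgraph of $\Lambda(X')$ whenever $X\subseteq X'$. For the same reason, the containment in Lemma~\ref{lem:lambda} is induced.

Consequently, ``$\Lambda(X)$ contains a copy of a member of $\cF$'' is a fast local property, in both the induced and the non-induced version. It holds for $\partial_r$. By Theorem~\ref{thm:acyclic} it holds for an acyclic complex, and Lemma~\ref{lem:lambda} gives the required unfolding.
\end{proof}

\section{Long Induced Cycles and Detection}

We prove Corollary~\ref{cor:licl} by checking the criterion of Theorem~\ref{thm:degen}.

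\mypar{Short Induced Cycles}
Let $\LICL(H)\le5$, and fix an oriented cover. By~\cite[Theorem~4.1]{BPS21}, the sources of the orientation can be arranged in a tree such that, for every vertex $v$, the sources that reach $v$ form a subtree. Label each source by a set of the cover that contains it. This set contains everything the source reaches. In the resulting unfolding, all sources that reach $v$ hold the same copy of $v$. These copies form an induced copy of $H$, which proves (a).

\mypar{Regular Patterns}
Let $H$ be $\Delta$-regular, with an induced cycle $C$ of length at least six. Cut $C$ into three paths at three pairwise non-adjacent vertices. Orient each path away from one of its inner vertices. Orient the edges between $C$ and $W=V(H)\setminus V(C)$ towards $W$, and orient $H[W]$ acyclically. Adding $W$ to each of the three paths gives an oriented cover.

Any unfolding consists of one copy of $W$ and a forest, and each vertex of the forest has $\Delta-2$ neighbors in $W$. A copy of $H$ would have to use some vertices of the forest. One of them has at most one neighbor among the others, and so has degree at most $\Delta-1$ in the copy. This is impossible. The cover has three sets, so the lower bound needs only Theorem~\ref{thm:forest}. This proves (b).

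\mypar{Easy Patterns with Long Induced Cycles}
For $t\ge3$, start from $K_{t,t}$ with sides $A$ and $B$, and add a new common neighbor for each pair of vertices of $B$. The resulting graph $H_t$ has an induced cycle of length $2t$. It is bipartite, with $B$ as one side. Fix an oriented cover.

Suppose that some set $E$ of the cover contains $B$. A vertex outside $E$ has no in-neighbor, so every set containing it contains all its neighbors, and these lie in $E$. Hence the unfolding along a star with center $E$ and one leaf for each other set contains $H_t$.

Suppose that no set contains $B$. The first vertex of $A\cup B$ in a topological order points to the whole opposite side, so it lies in $B$. A set $E$ containing this vertex contains $A$. Choose $b\in B\setminus E$. No vertex of $A$ points to $b$, so $b$ points to all of $A$. Let $E'$ be a set containing $b$. A star with center $E$ and $M$ leaves labeled $E'$ unfolds to a graph containing $K_{t,M}$. For large $M$ this graph contains $H_t$, which proves (c).

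\section{Conclusion}

Under two conjectures, we have shown that a finite family of patterns can be detected in near-linear time exactly when it survives unfolding. For a single graph this means being a forest. In bounded degeneracy graphs it gives a class strictly larger than the one known for homomorphism counting. We close with two questions.

Conjecture~\ref{conj:tri} is a tight bound, and the exponents we obtain from it are small and depend on the pattern. It enters only through the case of graphs, Theorem~\ref{thm:forest}; triangle hardness in Lemma~\ref{lem:flag} is a special case of that theorem. Can Theorem~\ref{thm:forest} be derived from a superlinear bound for triangle detection alone?

Approximate counting lies between detection and exact counting. Our lower bounds apply to it, but our algorithm may stop at an unfolding without learning how many copies there are. Which patterns can be counted approximately in near-linear time in bounded degeneracy graphs?

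\end{document}
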